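\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title{Simple cubulated groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\wG}{\widetilde\Gamma}

\begin{document}

\begin{abstract}
Let $\Lambda_1,\Lambda_2$ be graph products of finitely generated free groups over finite graphs that are not joins. We show that, if the ranks of the free groups are large enough, then some simple group is an exact product of $\Lambda_1$ and $\Lambda_2$, and acts freely and cocompactly on the same CAT(0) cube complex as $\Lambda_1\times\Lambda_2$. Consequently there are finitely presented simple groups of every finite cohomological dimension $n\geq 2$, and every right-angled Artin group embeds in a simple group with a finite classifying space. Finite quotients are excluded by Tutte's theorem on cubic graphs, and infinite proper quotients by a criterion that only involves balls of radius~$2$.
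\end{abstract}
\maketitle

\section{Introduction}

The first non-trivial simple groups with a finite classifying space were found by M.~Burger and S.~Mozes \cite{BM2}. Like the non-residually finite groups of D.~Wise \cite{Wise}, they act freely and cocompactly on a product of two trees. Many more such groups are known today, see \cite{BK,LLM,Radu} and the survey \cite[Section~4]{CapSurvey}. All of them have cohomological dimension~$2$. The other classical sources of finitely presented infinite simple groups, namely the relatives of Thompson's groups and the Kac--Moody lattices \cite{CR}, give groups of infinite cohomological dimension over $\ZZ$. This raises the question which finite dimensions can occur, and in particular whether simple groups can act geometrically on CAT(0) complexes of arbitrarily large dimension in an essential way.

The first step beyond dimension~$2$ was recently taken by M.~Amir and N.~Lazarovich \cite{AL}. They construct simple cocompact lattices in certain $3$-dimensional spaces, namely products of a tree with the Davis complex of an Odd graph. In higher dimensions, non-residually finite lattices in products have been constructed by S.~Hughes \cite{Hughes}. We are, however, not aware of any finitely presented simple group of finite cohomological dimension at least~$4$ in the literature. In this paper we show that every dimension $n\geq2$ occurs, with torsion-free groups, and that both factors of the product can be modelled on an arbitrary irreducible graph.

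Let $L$ be a non-empty finite simple graph. We call $L$ \textbf{irreducible} if it is not a join, that is, if its complement is connected. We write $\omega(L)$ for the largest size of a clique. Given a group at each vertex of $L$, the \textbf{graph product} is obtained from their free product by making adjacent vertex groups commute. When the vertex groups are finitely generated free groups, this is a right-angled Artin group.

\begin{thm}\label{thm:Main}
Let $L_1,L_2$ be irreducible graphs. There is an integer $\rho$ with the following property. For $i=1,2$, let $\Lambda_i$ be a graph product over $L_i$ of free groups of finite ranks $\geq\rho$. Then there exists a simple group $\Gamma$ such that:
\begin{enumerate}[(i)]
\item $\Gamma$ contains $\Lambda_1$ and $\Lambda_2$ as undistorted subgroups, with $\Gamma=\Lambda_1\Lambda_2$ and $\Lambda_1\cap\Lambda_2=\{1\}$.
\item $\Gamma$ and $\Lambda_1\times\Lambda_2$ act freely and cocompactly on one and the same CAT(0) cube complex, of dimension $\omega(L_1)+\omega(L_2)$.
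\item The Euler characteristic of $\Gamma$ is $\chi(\Lambda_1)\chi(\Lambda_2)$.
\end{enumerate}
\end{thm}

The construction is explicit. If $L_1$ and $L_2$ are single vertices, the complex is a product of two trees and we are in the setting of Burger and Mozes. Other choices give the following answer to the question above.

\begin{cor}\label{cor:Dim}
For every $n\geq2$ there are infinitely many pairwise non-isomorphic simple groups of cohomological dimension $n$, each of which is a duality group and is the fundamental group of a compact non-positively curved cube complex of dimension $n$.
\end{cor}

For odd $n$ these groups can be chosen with negative Euler characteristic. That cannot happen for a perfect group with a finite $2$-dimensional classifying space.

Right-angled Artin groups are known to embed in the finitely presented simple Brin--Thompson groups \cite{BBM}, which have infinite dimension. In fact one extra dimension is enough.

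\begin{cor}\label{cor:Embed}
Every finitely generated right-angled Artin group of dimension $k\geq1$ is an undistorted subgroup of a simple group which is the fundamental group of a compact non-positively curved cube complex of dimension $k+1$.
\end{cor}

By \cite{HW}, the fundamental group of every compact special cube complex therefore embeds in a simple group with a finite classifying space. By \cite{Agol}, this covers a finite index subgroup of every closed hyperbolic $3$-manifold group.

A group is simple if it has no non-trivial finite quotient and is \textbf{just-infinite}, meaning that it is infinite while its proper quotients are finite. We obtain both properties from local data. For the first one, we use the idea behind P.-E.~Caprace's irreducibility criterion for lattices in products of trees \cite{Cap}. There, a reducible lattice is turned into a finite group acting on finite graphs with the same $2$-transitive local actions, and this is played against the bounds of Trofimov--Weiss \cite{TW} on vertex stabilizers. We apply this reasoning to an arbitrary finite quotient. It yields a locally $2$-transitive action on a finite cubic graph that violates Tutte's bound, the valency~$3$ ancestor of those results (Lemma~\ref{lem:Tutte}). Only six generators are involved, so the argument is insensitive to the dimension.

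For the second property, we follow the scheme of \cite{BM2}, as do \cite[Section~4]{Cap} and \cite{AL}: local conditions force the closures of the two projections to be large, and the normal subgroup theorem of Bader--Shalom \cite{BS} then applies. The main new step is a local-to-global argument valid in all dimensions (Proposition~\ref{prop:Thin}). It plays the role that \cite[\S3.3]{BM1} plays for trees, and leads to the just-infiniteness criterion of Corollary~\ref{cor:JI}.

Theorem~\ref{thm:Main} concerns products of exactly two irreducible complexes. It says nothing about the existence of a simple lattice in a product of three trees.

\section{Preliminaries}

\subsection{Cube complexes attached to a graph}\label{sec:Complex}

We refer to \cite{Sageev} for CAT(0) cube complexes and to \cite{Davis} for right-angled Coxeter groups. Distances are measured in the $1$-skeleton, and half-spaces and convex sets are regarded as sets of vertices. We use the following standard facts without further mention. The convex hull of a finite connected subgraph is finite, and the hyperplanes crossing it are those dual to the edges of the subgraph. An automorphism fixing the subgraph pointwise fixes its hull pointwise. An edge that leaves a convex set is dual to a hyperplane which does not cross that set.

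Let $L$ be a non-empty finite simple graph. Its vertices are called \textbf{types}, and their set is denoted by $S$. A type is not adjacent to itself, so \emph{non-adjacent types may be equal}. Let $A=\bigsqcup_{s\in S}A_s$ be a finite set of \textbf{letters}, with $d_s=|A_s|\geq2$. Set
$$W=\langle A\mid a^2=1,\ aa'=a'a\text{ if the types of $a,a'$ are adjacent}\rangle .$$
Let $\Sigma$ be the Davis complex of $W$. This is the CAT(0) cube complex with vertex set $W$ and edges $\{w,wa\}$. Such an edge is given the type of $a$. A set of edges at a vertex spans a cube if and only if their types are pairwise adjacent. Thus every hyperplane has a type, and crossing hyperplanes have adjacent types.

Replacing each letter by its type defines a homomorphism $\pi$ from $W$ to the right-angled Coxeter group of $L$. Consider the vertices $w$ for which $\pi(w)$ is the product of the members of a (possibly empty) clique $\kappa(w)$ of $L$. They span a subcomplex of $\Sigma$, and we let $X$ be its connected component containing $1$. A vertex $v$ of $X$ with $\kappa(v)=\varnothing$ is called a \textbf{chamber}. Let $\Aut^0(X)$ be the group of automorphisms of $X$ that preserve the function $\kappa$. It is totally disconnected and locally compact, and it preserves the types of edges. Finally, set
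$$\Lambda=\langle aa'\mid a,a'\text{ have the same type}\rangle\leq W .$$
The group $W$ is the graph product of the groups $\langle A_s\rangle$, and the elements of even length in $\langle A_s\rangle$ form a free group of rank $d_s-1$. By the normal form theorem \cite{Green}, the group $\Lambda$ is the graph product over $L$ of these free groups.

\begin{lem}\label{lem:X}
The following assertions hold.
\begin{enumerate}[(i)]
\item An edge of type $s$ at a vertex $v\in X$ lies in $X$ if and only if $\kappa(v)\cup\{s\}$ is a clique. The complex $X$ is convex in $\Sigma$ and has dimension $\omega(L)$.
\item The set of chambers is $\Lambda$. The group $\Lambda$ acts on $X$ by elements of $\Aut^0(X)$, and is transitive on each fibre of $\kappa$.
\item An automorphism of $\Sigma$ which preserves the types of edges and fixes a vertex of $X$ restricts to an element of $\Aut^0(X)$.
\item An element of $\Aut^0(X)$ that stabilizes a cube fixes it pointwise. In particular, elements of finite order fix a vertex.
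\end{enumerate}
\end{lem}
\begin{proof}
The first statement of (i) is immediate. It implies that a cube of $\Sigma$ at $v$ lies in $X$ as soon as its edges at $v$ do. So $X$ is locally convex and connected, hence convex. It contains all cubes at $1$, which gives the dimension.

Consider the elements $\lambda a_1\cdots a_j$, where $\lambda\in\Lambda$ and the letters $a_i$ have pairwise adjacent types. They are vertices of $X$. Their set is closed under crossing an edge of $X$: either the new letter $a$ can be appended, or it has the type of some $a_i$, and then $a_ia$ can be moved to the left and absorbed in $\lambda$. So these are all the vertices of $X$. Such a vertex is a chamber only if $j=0$. Replacing $a_i$ by a letter of the same type does not change the $\Lambda$-orbit, and (ii) follows.

An automorphism $g$ preserving types satisfies $\pi(g(v))=\pi(g(1))\pi(v)$ for all $v$. If it fixes a vertex, then $\pi\circ g=\pi$, whence (iii). For (iv), note that $\kappa$ is injective on the vertices of a cube, and that a finite group of isometries of a complete CAT(0) space fixes a point.
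\end{proof}

We must use $X$ rather than $\Sigma$, because the group of type-preserving automorphisms of $\Sigma$ maps onto the Coxeter group of $L$, which is usually infinite.

\subsection{Sites and local action}\label{sec:Sites}

We shall often use the following observation.
\begin{itemize}
\item[$(*)$] If two distinct edges at a vertex $v$ of $X$ have non-adjacent types, then the two half-spaces into which they lead from $v$ are disjoint.
\end{itemize}
Indeed, the two hyperplanes do not cross, and $v$ and its two neighbours occupy the other three quadrants.

Suppose that $X$ has edges of type $s$ at $v$. The set $E(v,s)$ of the $d_s$ hyperplanes of $X$ dual to them is called a \textbf{site}, and we say that it \textbf{occurs at} $v$. The \textbf{branches} of the site are the half-spaces into which these edges lead. They are pairwise disjoint by $(*)$, and this property shows that they depend only on the site and not on $v$. It follows that a site does not occur at any vertex of one of its branches, and that a geodesic crosses at most two hyperplanes of a site. If $v'$ is joined to $v$ by an edge whose type is adjacent to $s$, then $E(v',s)=E(v,s)$.

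Let $H\leq\Aut^0(X)$. The pointwise stabilizer of a set of vertices $C$ is denoted by $H_C$. The group $H_v$ permutes the hyperplanes of each site occurring at $v$. Our two local conditions on $H$ are the following.
\begin{description}
\item[(Loc1)] For every vertex $v$, the group induced by $H_v$ on the edges at $v$ contains the direct product of the alternating groups of the sites occurring at $v$.
\item[(Loc2)] Let $y\neq y'$ be joined to a vertex $x$ by edges of the same type $t$. Let $s$ be a type that is not adjacent to $t$, and such that $X$ has edges of type $s$ at $y$. Then some element of $H$ fixes $x,y,y'$, acts trivially on $E(y,s)$ and acts non-trivially on $E(y',s)$.
\end{description}

\subsection{Tilings and their lattices}\label{sec:Tilings}

Let $L_1,L_2$ be graphs with sets of types $S_1,S_2$ and alphabets $A,B$. Let $W_i,\Sigma_i,X_i,\Lambda_i$ be as above. A \textbf{tiling} is a partition of $A\times B$ into \textbf{tiles} $\{a,a'\}\times\{b,b'\}$, where $a,a'$ have the same type and $b,b'$ have the same type. We allow $a=a'$ and $b=b'$. The cell $(a',b')$ is called \textbf{opposite} to $(a,b)$. Two letters $a\in A$ and $b\in B$ \textbf{interact} if the tile containing $(a,b)$ has more than one cell. The tiling is \textbf{admissible} if no letter interacts with two letters of adjacent types. When $L_1$ and $L_2$ are single vertices, tilings are the structure sets of \cite{LLM}.

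Given an admissible tiling, let $\wG$ be the quotient of $W_1*W_2$ by the relations
$$ba=a'b'\qquad\text{whenever $(a',b')$ is opposite to $(a,b)$.}$$
Since all letters are involutions, this is symmetric in $A$ and $B$. Letters $a\in A$ and $b\in B$ that do not interact commute. Let $\Gamma\leq\wG$ be generated by the images of $\Lambda_1$ and $\Lambda_2$. We call it the \textbf{lattice of the tiling}.

\begin{prop}\label{prop:Lattice}
For every admissible tiling, we have:
\begin{enumerate}[(i)]
\item $\wG$ acts on $\Sigma_1$ and $\Sigma_2$, preserving types. The group $W_i$ acts on $\Sigma_i$ by left translations and fixes the vertex $1$ of $\Sigma_{3-i}$. The action on the vertices of $\Sigma_1\times\Sigma_2$ is free and transitive.
\item $\Gamma$ is a subgroup of $\Aut^0(X_1)\times\Aut^0(X_2)$ acting freely and cocompactly on $X_1\times X_2$. Moreover $\Gamma=\Lambda_1\Lambda_2$ and $\Lambda_1\cap\Lambda_2=\{1\}$.
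\item For every vertex $x$ of $X_i$, viewed as an element of $W_i$, we have $x\Lambda_{3-i}x^{-1}\leq\Gamma$.
\item $\chi(\Gamma)=\chi(\Lambda_1)\chi(\Lambda_2)$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the transducer with set of states $B$ which, on reading $a$ in state $b$, writes $a'$ and passes to state $b'$, where $(a',b')$ is opposite to $(a,b)$. Each $b$ defines a map $\tilde b$ on words over $A$, with $\tilde b(au)=a'\,\tilde b'(u)$.

On reading $aa$ the transducer writes $a'a'$ and returns to its initial state. Now let $a_1,a_2$ have adjacent types. A state $b$ interacts with at most one of them, say not with $a_2$. Let $(a_1',b')$ be opposite to $(a_1,b)$. Either $b'=b$ or $b'$ interacts with $a_1$, so in both cases $b'$ does not interact with $a_2$. Hence the inputs $a_1a_2$ and $a_2a_1$ produce the outputs $a_1'a_2$ and $a_2a_1'$, and the same final state. Therefore $\tilde b$ descends to a map $W_1\to W_1$ which fixes $1$ and sends edges to edges of the same type.

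The cell opposite to $(a',b)$ is $(a,b')$. Thus $\tilde b\tilde b(au)=a\,\tilde b'\tilde b'(u)$, and $\tilde b^2=1$ by induction on the length. So $\tilde b$ is an automorphism of $\Sigma_1$. Let $b_1,b_2$ have adjacent types and let $a\in A$. As before, we may assume that neither $a$ nor $a'$ interacts with $b_2$, where $(a',b_1')$ is opposite to $(a,b_1)$. Then
$$\tilde b_1\tilde b_2(au)=a'\,\tilde b_1'\tilde b_2(u)\qquad\text{and}\qquad\tilde b_2\tilde b_1(au)=a'\,\tilde b_2\tilde b_1'(u),$$
so $\tilde b_1$ and $\tilde b_2$ commute, again by induction. If we let $A$ act by left translations, the relations $ba=a'b'$ hold by construction. This defines the action of $\wG$ on $\Sigma_1$, and the action on $\Sigma_2$ is defined symmetrically.

By the relations, the multiplication map $W_1\times W_2\to\wG$ is onto. Its composite with the orbit map of $(1,1)$ is $(u,w)\mapsto(u,u\cdot w)$, which is a bijection. So both maps are bijective, and (i) holds.

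By Lemma~\ref{lem:X}(ii) and (iii), both $\Lambda_1$ and $\Lambda_2$ act on $X_1$ and $X_2$ preserving $\kappa$. So does $\Gamma$, and its action on the product is free by (i) and Lemma~\ref{lem:X}(iv). Suppose that $\gamma\in\wG$ maps $(1,1)$ to a pair of chambers $(\lambda_1,\mu)$. Then $\lambda_1^{-1}\gamma$ maps $(1,1)$ to a pair $(1,\lambda_2)$ with $\lambda_2\in\Lambda_2$, so $\gamma=\lambda_1\lambda_2$ by (i). In particular $\Gamma=\Lambda_1\Lambda_2$. The intersection $\Lambda_1\cap\Lambda_2$ fixes $(1,1)$ and is thus trivial.

Let $x$ be a vertex of $X_1$ and $\lambda\in\Lambda_2$. The element $x\lambda x^{-1}$ fixes $x$, so it preserves $X_1$ and $\kappa$. On $\Sigma_2$, each of $x$ and $\lambda$ preserves $X_2$ and $\kappa$. So $x\lambda x^{-1}$ maps $(1,1)$ to a pair of chambers. This and its symmetric version prove (iii).

It follows from (iii) and Lemma~\ref{lem:X}(ii) that $\Gamma$ has exactly one orbit of vertices in $X_1\times X_2$ for each pair of cliques. So the action is cocompact, and the number of orbits of cubes of each dimension does not depend on the tiling. The tiling by single cells has lattice $\Lambda_1\times\Lambda_2$, and (iv) follows.
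\end{proof}

\subsection{A passage to finite cubic graphs}

An \textbf{$\ell$-arc} in a graph is a non-backtracking walk of length $\ell$.

\begin{thm}[Tutte \cite{Tutte1,Tutte2}]\label{thm:Tutte}
Let $Y$ be a finite connected simple cubic graph. If $\Aut(Y)$ is transitive on $1$-arcs, then it acts freely and transitively on $\ell$-arcs for some $\ell\leq5$.
\end{thm}

The relations in the next lemma define a lattice in a product of two cubic trees which is due to N.~Radu, who showed that it is not residually finite, see \cite{Radu} and \cite[Section~4]{CapSurvey}. Closely related examples appear in \cite{BK}, and Radu's group also enters the constructions of \cite{TMW}. So the conclusion of the lemma is not new. The proof we give is the transfer to finite graphs described in the introduction.

\begin{lem}\label{lem:Tutte}
Let $Q$ be a finite group and let $a,a',c,x,y,z\in Q$ be elements of order at most~$2$ such that
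$$xax=a',\quad a'ya'=z,\quad cxc=y,\quad [a,y]=[a,z]=[c,z]=1.$$
Then $(aa')^4=1$.
\end{lem}
\begin{proof}
Set $V=\langle x,y,z\rangle$ and $V_0=\langle y,z,xyx,xzx\rangle$, so that $V=V_0\cup V_0x$. Conjugation by $a$ fixes $y$ and $z$ and swaps $xyx$ with $xzx$. Conjugation by $a'$ swaps $y$ with $z$ and fixes $xyx$ and $xzx$. So $(aa')^2$ centralizes $V_0$. On the other hand it is inverted by $x$. Hence it suffices to show that $x\in V_0$.

Suppose that $x\notin V_0$. Then $x\notin\{1,y,z\}$, and conjugating by $c$ and $a'$ shows that $x,y,z$ are three distinct involutions. The Cayley graph $Y$ of $V$ with respect to them is a finite connected simple cubic graph. Define a permutation $\alpha$ of $V$ by
$$\alpha(v)=ava,\qquad\alpha(vx)=avax\qquad(v\in V_0).$$
It maps $x$-edges to $x$-edges, and it preserves the $y$-edges and the $z$-edges inside $V_0$. Since $vxy=v(xyx)x$, it exchanges the $y$-edges and the $z$-edges inside $V_0x$. So $\alpha\in\Aut(Y)$. It fixes the vertex $x$ and swaps its neighbours $xy$ and $xz$.

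A conjugate of $\alpha$ by a translation therefore fixes $1$ and swaps $y$ with $z$. Conjugation by $c$ is an automorphism of $Y$ which fixes $1$ and swaps $x$ with $y$. Thus the local action of $\Aut(Y)$ is $\Sym(3)$ and Theorem~\ref{thm:Tutte} applies. But $\alpha$ is non-trivial and fixes every vertex of the infinite non-backtracking walk $1,y,yz,yzy,\dots$. This is a contradiction.
\end{proof}

\subsection{On subgroups of products of symmetric groups}

The following form of Goursat's lemma is well known. Call a homomorphism to $\Sym(\Omega)$ \textbf{large} if its image contains $\Alt(\Omega)$.

\begin{lem}\label{lem:Goursat}
Let $P$ be a group and let $\varphi_i\colon P\to\Sym(\Omega_i)$ be large homomorphisms, where $1\leq i\leq m$ and $5\leq|\Omega_i|<\infty$.
\begin{enumerate}[(i)]
\item If $\varphi_1$ is non-trivial on each of finitely many normal subgroups of $P$, then it is large on their intersection.
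\item If the kernels of the $\varphi_i$ are pairwise distinct, then the image of $P$ in $\prod_i\Sym(\Omega_i)$ contains $\prod_i\Alt(\Omega_i)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), the image of each subgroup contains the perfect group $\Alt(\Omega_1)$. So does the image of their iterated commutator, which lies in their intersection. In (ii), no kernel contains another one, because the proper quotients of $\varphi_j(P)$ have order at most~$2$. By (i), each $\varphi_i$ is large on $\bigcap_{j\neq i}\ker\varphi_j$.
\end{proof}

\section{Lattices with large local actions and no finite quotients}\label{sec:Construction}

We now construct the groups of Theorem~\ref{thm:Main}. Their simplicity will be deduced in Section~\ref{sec:Proofs} from the following statement.

\begin{thm}\label{thm:Tiling}
Let $L_1,L_2$ be irreducible graphs. If the numbers $d_s$, for $s\in S_1\sqcup S_2$, are all sufficiently large, then there is an admissible tiling whose lattice $\Gamma$ has the following properties:
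\begin{enumerate}[(i)]
\item The image of $\Gamma$ in $\Aut^0(X_i)$ satisfies (Loc1) and (Loc2), for $i=1$ and $2$.
\item $\Gamma$ has no non-trivial finite quotient.
\end{enumerate}
\end{thm}

As in \cite{BM2,LLM,Radu}, we start from a few prescribed tiles and complete them. The additional constraint here is admissibility, and it is met by walking in the complements of $L_1$ and $L_2$.

\subsection{The standing notation and the initial tiles}

We speak of the two \textbf{sides} $(S_1,A)$ and $(S_2,B)$. Fix $s_0\in S_1$ and $t_0\in S_2$. For any type $s$, let $\bar s$ be the element of $\{s_0,t_0\}$ on the side that does not contain $s$.

All tiles with more than one cell will be \textbf{dominoes}. If $u\neq u'$ are letters of the same type and $p$ is a letter on the other side, we write $[p\mid u,u']$ for the tile whose two cells pair $p$ with $u$ and with $u'$. We call $p$ its \textbf{pivot}. The corresponding relation is $pup=u'$. A family of disjoint dominoes defines a tiling, in which all remaining tiles are single cells. In that tiling, a letter $p\in B$ acts on the set $A$ of neighbours of $1\in\Sigma_1$ as the product of the transpositions $(u\ u')$ over the dominoes with pivot $p$. The same holds with the sides exchanged.

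We begin with the following letters and dominoes. All letters introduced are distinct.
\begin{enumerate}[(D1)]
\item For each type $s$, we take letters $r_s,r'_s$ of type $s$, a letter $c_s$ of type $\bar s$, and the domino
$$[c_s\mid r_s,r_s'].$$
The letter $r_s$ is called the \textbf{root} of type $s$.
\item For each ordered pair $(t,s)$ of non-adjacent types on the same side, including the pairs with $t=s$, we take a letter $e$ of type $t$, letters $f,f'$ of type $\bar s$, letters $g,g'$ of type $s$, and the dominoes
$$[e\mid f,f'],\qquad[f'\mid g,g'].$$
\item We take letters $a,a',c$ of type $s_0$, letters $x,y,z,r''$ of type $t_0$, and the dominoes
$$[x\mid a,a'],\quad[a'\mid y,z],\quad[c\mid x,y],\quad[a\mid r_{t_0},r'_{t_0}],\quad[a'\mid r'_{t_0},r''].$$
\end{enumerate}
These dominoes are pairwise disjoint. So far each letter interacts with letters of a single type, except for the letters $f'$ of (D2), which interact with the non-adjacent types $t$ and $s$.

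\subsection{Completing the tiling}

For each ordered pair $(s,t)$ of types on different sides, we add three letters $p^i_{s,t}$ of type $s$, indexed by $i\in\ZZ/3$. They are called the \textbf{connectors for $t$}.

Fix a type $t$, and let $Z_t$ be the set of letters of type $t$ introduced so far, other than the root. To each $u\in Z_t$ we assign a connector $p(u)$ for $t$. If $u=p^i_{t,s}$, we set $p(u)=p^{i+1}_{s,t}$. Otherwise $u$ already interacts with a letter of some type $s$, and we set $p(u)=p^0_{s,t}$.

Join two connectors for $t$ if they are distinct and have non-adjacent types. The resulting graph is connected, since $L_1$ and $L_2$ are irreducible, and the three connectors of any given type form a triangle. So, for every sufficiently large $n$, there is a walk $q_1,\dots,q_{n-1}$ in this graph, together with pairwise distinct indices $j(u)$ for $u\in Z_t$, such that
$$q_{j(u)-1},\quad q_{j(u)},\quad p(u)$$
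are the three connectors for $t$ of one and the same type. We add $n$ letters $v_1,\dots,v_n$ of type $t$, called \textbf{fillers}, and the following dominoes:
\begin{enumerate}[(D1)]
\setcounter{enumi}{3}
\item $[q_j\mid v_j,v_{j+1}]$ for $1\leq j<n$, and $[p(u)\mid u,v_{j(u)}]$ for $u\in Z_t$.
\end{enumerate}
This is done for every type $t$. The number $n$ may depend on $t$, so the total number $d_t$ of letters of type $t$ can take any sufficiently large value.

\begin{lem}\label{lem:Admissible}
The dominoes (D1)--(D4) are pairwise disjoint and define an admissible tiling. Moreover:
\begin{enumerate}[(i)]
\item Fillers and roots are not pivots. Fillers interact only with connectors. Roots interact neither with connectors nor with roots.
\item The pairs $\{u,u'\}$ appearing in the dominoes (D4) form a connected graph on the set of letters of type $t$ other than $r_t$.
\end{enumerate}
\end{lem}
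\begin{proof}
The cells covered in (D4) involve a connector, and those covered in (D1)--(D3) do not. Two dominoes of (D4) with the same pivot are disjoint, because the pivots used at a given filler are distinct and each $u\in Z_t$ is attached only once. Two dominoes of (D4) with different pivots can only meet in a cell pairing connectors $p^i_{s,t}$ and $p^j_{t,s}$. This would require both $i=j+1$ and $j=i+1$, which is impossible modulo~$3$.

A connector for $t$ interacts only with letters of type $t$. A filler interacts with at most three letters, and their types are pairwise non-adjacent by the choice of the walk. For the other letters, (D4) creates no interaction with a new type. So the tiling is admissible. Assertions (i) and (ii) are clear from the construction.
\end{proof}

For the rest of this section, $\Gamma$ denotes the lattice of this tiling.

\subsection{The local conditions hold}

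\begin{proof}[Proof of Theorem~\ref{thm:Tiling}(i)]
We treat $X_1$, the other case being identical. By Proposition~\ref{prop:Lattice}(iii), for every vertex $w$ of $X_1$ the group $w\Lambda_2w^{-1}$ lies in $\Gamma$. It acts on $\Sigma_1$ around $w$ as $\Lambda_2$ does around $1$. For each type, $X_1$ contains either all or none of the edges of that type at a given vertex. So it is enough to study the action of $\Lambda_2$ on the ball of radius~$2$ around $1\in\Sigma_1$.

Let $P\leq\Sym(A)$ be the group induced by $\Lambda_2$. It contains the permutation induced by any letter $b\in B$, since $bv\in\Lambda_2$ for a filler $v$ of the same type, and $v$ acts trivially on $A$. For $s\in S_1$, the letter $c_s$ induces the transposition $(r_s\ r'_s)$. By Lemma~\ref{lem:Admissible}, the connectors generate a group which fixes $r_s$ and is transitive on $A_s\setminus\{r_s\}$. So $P$ contains all transpositions $(r_s\ u)$ with $u\in A_s\setminus\{r_s\}$, and $P=\prod_s\Sym(A_s)$. This gives (Loc1).

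Let $t,s\in S_1$ be non-adjacent and let $e,f,f',g,g'$ be the corresponding letters of (D2). Choose a filler $e_0$ of type $t$ and a filler $v$ of type $\bar s$, and set $\lambda=fv\in\Lambda_2$. By Lemma~\ref{lem:Admissible}(i), we have
$$\lambda e_0=e_0\,fv\qquad\text{and}\qquad\lambda e=e\,f'v .$$
So $\lambda$ fixes the vertices $1$, $e_0$ and $e$. It acts on the edges at $e_0$ as $fv$ acts on $A$, that is, trivially. It acts on the edges at $e$ as $f'v$ acts on $A$, that is, as the transposition $(g\ g')$ of $A_s$. Since $P$ is $2$-transitive on $A_t$, conjugates of $\lambda$ do the same for every ordered pair of distinct letters of type $t$. This gives (Loc2).
\end{proof}

\subsection{Every finite quotient is trivial}

\begin{proof}[Proof of Theorem~\ref{thm:Tiling}(ii)]
Let $N$ be a normal subgroup of finite index in $\Gamma$. For letters $u,u'$ of the same type, write $u\sim u'$ if $uu'\in N$. This is an equivalence relation. Say that a type \textbf{collapses} if all its letters are equivalent. We must show that every type collapses. We shall use the following remark.
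\begin{itemize}
\item[$(\dagger)$] Let $u,u',w$ have the same type. If some $\gamma\in N$ satisfies $\gamma u\gamma^{-1}=u'$ and commutes with $w$, then $u\sim u'$.
\end{itemize}
Indeed $uw\in\Gamma$, so $N$ contains $\gamma(uw)\gamma^{-1}(uw)^{-1}=u'u$.

\medskip\noindent\textbf{Step 1.} \textit{We have $r_{t_0}\sim r'_{t_0}$.}

\smallskip
Let $\Delta\leq\wG$ be generated by the letters of types $s_0$ and $t_0$. Each of its elements is the product of a word in the former letters and a word in the latter ones. The parities of the two lengths define a homomorphism $\Delta\to(\ZZ/2)^2$ whose kernel lies in $\Gamma$. So $N$ contains a normal subgroup of finite index of $\Delta$. The letters $a,a',c,x,y,z$ of (D3) satisfy the relations of Lemma~\ref{lem:Tutte}. Therefore $(aa')^4\in N$.

Conjugation by $aa'$ permutes $r_{t_0},r'_{t_0},r''$ cyclically, in this order. Hence so does conjugation by $(aa')^4$. Now apply $(\dagger)$ with a filler $w$.

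\medskip\noindent\textbf{Step 2.} \textit{If $r_t\sim r'_t$, then $t$ collapses.}

\smallskip
Let $[p\mid u,u']$ be a domino of (D4) with $u\sim r_t$. There is a letter $w$ of the same type as $p$ which commutes with $r_t$ and $u$: by Lemma~\ref{lem:Admissible}(i), we may take the root if $u$ is a connector, and a filler otherwise. Since $p$ commutes with $r_t$, the element $pw\in\Gamma$ conjugates $r_tu$ to $r_tu'$. So $u'\sim r_t$, and we conclude by Lemma~\ref{lem:Admissible}(ii).

\medskip\noindent\textbf{Step 3.} \textit{If $\bar s$ collapses, then $r_s\sim r'_s$.}

\smallskip
Let $v$ be a filler of type $\bar s$. Then $c_sv\in N$. This element conjugates $r_s$ to $r'_s$ and commutes with the fillers of type $s$, so $(\dagger)$ applies.

\medskip
By Steps 1 and 2, the type $t_0$ collapses. By Steps 3 and 2, so does every type in $S_1$, in particular $s_0$, and then every type in $S_2$. Thus $N=\Gamma$.
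\end{proof}

\section{The normal subgroup property}

It remains to exclude infinite proper quotients. Until the end of Section~\ref{sec:Normal} we consider a single complex $X$ as in Section~\ref{sec:Complex}. We assume that $d_s\geq8$ for all $s$, and that $H\leq\Aut^0(X)$ is a closed subgroup satisfying (Loc1) and (Loc2).

\subsection{Stabilizers of thin convex sets}

A finite non-empty convex set $C$ is called \textbf{thin} if it is crossed by at most three hyperplanes of each site. The hull of a geodesic is thin, and it remains so if one edge is attached to the geodesic. Let $\xi$ be a site occurring in $C$, that is, at some vertex of $C$. We write $\xi^C$ for the set of hyperplanes of $\xi$ that do not cross $C$. The group $H_C$ permutes $\xi^C$ and fixes the rest of $\xi$. If $C$ is thin, then $|\xi^C|\geq5$. By the \textbf{kernel of $\xi$} in a group stabilizing $\xi$ we mean the subgroup acting trivially on $\xi$.

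\begin{prop}\label{prop:Thin}
Let $C$ be thin. Then the image of $H_C$ in $\prod_\xi\Sym(\xi^C)$ contains $\prod_\xi\Alt(\xi^C)$, where $\xi$ ranges over the sites occurring in $C$.
\end{prop}
\begin{proof}
We use induction on the number $k$ of hyperplanes crossing $C$. The case $k=0$ is (Loc1). Let $k\geq1$.

\medskip\noindent\textbf{Step 1.} \textit{Let $D$ be any thin set crossed by $k$ hyperplanes. Then $H_D\to\Sym(\xi^D)$ is large for every site $\xi$ occurring in $D$. Moreover, two distinct sites that occur at vertices of $D$ at distance less than $k$ have distinct kernels in $H_D$.}

\smallskip
In both cases the sites in question occur in a convex subset $D'\subset D$ crossed by fewer than $k$ hyperplanes, namely a vertex or the hull of a geodesic. Attaching edges of $D$ one at a time and taking hulls, we may assume that $D'$ is crossed by exactly $k-1$ hyperplanes. Then $D$ is the hull of $D'$ and one edge $\varepsilon$ leaving it.

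Choose an element of $\Alt(\xi^D)$ for every site $\xi$ occurring in $D'$. By induction, these permutations are induced by a single $h\in H_{D'}$. The hyperplane dual to $\varepsilon$ belongs to a site occurring in $D'$ and it crosses $D$, so it is fixed by $h$. Hence $h$ fixes $\varepsilon$, and $h\in H_D$. Both claims follow.

\medskip\noindent\textbf{Step 2.} \textit{Any two distinct sites occurring in $C$ have distinct kernels in $H_C$.}

\smallskip
Suppose that $\xi\neq\eta$ have the same kernel. Let $x_0,\dots,x_m$ be a geodesic in $C$ such that $\xi$ occurs at $x_0$ and $\eta$ occurs at $y=x_m$. By Step~1, we have $m=k$, so that $C$ is the hull of this geodesic, and $\eta$ does not occur at $x_i$ for $i<k$. In particular the type $s$ of $\eta$ is not adjacent to the type $t$ of the last edge.

By the induction hypothesis, some $g\in H$ fixes $x_0,\dots,x_{k-1}$ and maps $y$ to a vertex $y'\neq y$. Set $\eta'=g\eta=E(y',s)$. Since $g\xi=\xi$, the sites $\xi$ and $\eta'$ have the same kernel in $H_{gC}$. Consequently,
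\begin{equation}\label{eq:Same}
\text{$\eta$ and $\eta'$ have the same kernel in }H_{\{x_0,\dots,x_{k-1},y,y'\}}.
\end{equation}
If $k=1$, this contradicts (Loc2).

Assume that $k\geq2$, and let $D$ be the hull of $\{x_1,\dots,x_{k-1},y,y'\}$. It is thin and is crossed by $k$ hyperplanes. Let $\zeta$ be the site at $x_1$ that contains the hyperplane dual to the edge $\{x_1,x_0\}$. We claim that $\zeta,\eta,\eta'$ have pairwise distinct kernels in $H_D$.

The site $\zeta$ differs from $\eta$ and $\eta'$, since these do not occur at $x_1$. As $y$ and $y'$ are at distance $k-1$ from $x_1$, Step~1 applies to the pairs $(\zeta,\eta)$ and $(\zeta,\eta')$. We have $\eta\neq\eta'$ by (Loc2), and $y,y'$ are at distance~$2$. So Step~1 also applies to the pair $(\eta,\eta')$ when $k\geq3$. When $k=2$ we have $D=\{x_1,y,y'\}$, and the kernels of $\eta$ and $\eta'$ are distinct by (Loc2). This proves the claim.

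By Step~1 and Lemma~\ref{lem:Goursat}(ii), some $h\in H_D$ acts trivially on $\zeta$ and $\eta$, and non-trivially on $\eta'$. Being trivial on $\zeta$, it fixes $x_0$. This contradicts \eqref{eq:Same}.

\medskip
The proposition follows from Steps~1 and~2 and Lemma~\ref{lem:Goursat}(ii).
\end{proof}

\begin{cor}\label{cor:Orbits}
If $v,w$ are vertices at distance $k$, then the $H_v$-orbit of $w$ has at least $5^k$ elements. In particular $H$ is not discrete.
\end{cor}
\begin{proof}
Let $v=x_0,\dots,x_k=w$ be a geodesic. By Proposition~\ref{prop:Thin}, the pointwise stabilizer of $x_0,\dots,x_{j+1}$ has index at least $5$ in that of $x_0,\dots,x_j$. It remains to see that $H_{\{v,w\}}$ fixes the geodesic. The hyperplanes of a given type that separate $v$ from $w$ do not cross each other, so they are linearly ordered from $v$ to $w$. Hence $H_{\{v,w\}}$ fixes each of them, and the assertion follows.
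\end{proof}

\subsection{Pointwise stabilizers of half-spaces}

\begin{prop}\label{prop:Half}
Let $\xi$ be a site occurring at a vertex $x$, and let $\hh$ be a branch of $\xi$, bounded by the hyperplane $\hat\hh$. Then the action of $H_{\hh\cup\{x\}}$ on $\xi\setminus\{\hat\hh\}$ is large.
\end{prop}
\begin{proof}
Let $x'$ be the neighbour of $x$ in $\hh$. The compact group $P=H_{\{x,x'\}}$ stabilizes $\hh$. Let $P_n$ be the closed normal subgroup of $P$ consisting of the elements that fix all vertices of $\hh$ at distance at most $n$ from $x'$. By compactness, it suffices to show that the action of $P_n$ on $\xi\setminus\{\hat\hh\}$ is large for all $n$. For $P_0=P$ this follows from (Loc1). Assume that it holds for $P_n$.

Let $\eta$ be a site occurring at a vertex $y\in\hh$ at distance $n$ from $x'$, and let $K_\eta$ be its kernel in $P_n$. There are finitely many such sites, and the intersection of the groups $K_\eta$ lies in $P_{n+1}$ because $\hh$ is convex. By Lemma~\ref{lem:Goursat}(i), it is enough to show that each $K_\eta$ acts non-trivially on $\xi$.

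We have $\eta\neq\xi$, since $y$ lies in a branch of $\xi$. Let $C$ be the hull of a geodesic from $x$ to $y$ through $x'$. By Proposition~\ref{prop:Thin}, some $g\in H_C\leq P$ acts trivially on $\eta$ and non-trivially on $\xi$. The alternating group on $\xi\setminus\{\hat\hh\}$ has trivial centralizer, so there is $p\in P_n$ such that $[g,p]$ acts non-trivially on $\xi$. This commutator lies in $P_n$ and acts trivially on $\eta$. Hence it belongs to $K_\eta$, as required.
\end{proof}

\subsection{Non-trivial normal subgroups are cocompact}\label{sec:Normal}

The next proof uses the double commutator argument familiar from the simplicity theorems for automorphism groups of trees, wall spaces and right-angled buildings \cite{Tits,HP,CapRAB,DSS}.

\begin{prop}\label{prop:JNC}
Assume in addition that $L$ is irreducible and that $H$ is transitive on chambers. Then every non-trivial normal subgroup $N$ of $H$ is transitive on chambers.
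\end{prop}
\begin{proof}
For a half-space $\kk$, let $R(\kk)$ be the subgroup of $H$ fixing the complement of $\kk$ pointwise.

\medskip\noindent\textbf{Step 1.} \textit{$N$ contains $[R(\kk),R(\kk)]$ for some half-space $\kk$.}

\smallskip
Suppose first that $N$ acts freely on the vertices. Let $1\neq n\in N$ and let $v$ be a vertex. By Lemma~\ref{lem:X}(iv), the element $n$ has infinite order, so the set of vertices $n^jv$ is unbounded. All $H_v$-conjugates of $n$ move $v$ by the same distance, so there is only a finite number $c$ of them. Since $hn^jv=(hnh^{-1})^jv$ for $h\in H_v$, the $H_v$-orbit of each $n^jv$ has at most $c$ elements. This contradicts Corollary~\ref{cor:Orbits}.

Hence some $n\in N$ fixes a vertex and moves an edge at that vertex. The corresponding branch $\kk$ satisfies $n\kk\cap\kk=\varnothing$. For $g,h\in R(\kk)$, the element $ng^{-1}n^{-1}$ is supported in $n\kk$, so it commutes with $g$ and $h$. Therefore $[g,h]=[[g,n],h]\in N$.

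\medskip\noindent\textbf{Step 2.} \textit{Every half-space contains an $H$-translate of every other half-space.}

\smallskip
A half-space of type $s$ is called positive if the edges dual to its hyperplane enter it at vertices $v$ with $s\in\kappa(v)$, and negative otherwise. This does not depend on the edge, since the two directions of a square have different types.

Every hyperplane is dual to an edge at a chamber. Indeed, given an edge of type $s$ at a vertex $v$ with $s\notin\kappa(v)$, we can slide it along edges with types in $\kappa(v)$, all of which are adjacent to $s$, until we reach a chamber. In view of (Loc1), the group $H$ is thus transitive on the half-spaces of any given type and sign.

Let $\kk$ be a half-space of type $s$, and let $v\in\kk$ be the endpoint of an edge entering it. By $(*)$, any other edge at $v$ whose type is not adjacent to $s$ leads into a half-space contained in $\kk$. Using an edge of type $s$, we find in $\kk$ a half-space of type $s$ and of the opposite sign. If $\kk$ is negative, then $v$ can be chosen to be a chamber, and we find in $\kk$ a half-space of any type that is not adjacent to $s$. Since the complement of $L$ is connected, iterating these two operations produces all types and signs.

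\medskip\noindent\textbf{Step 3.} \textit{End of the proof.}

\smallskip
By Steps~1 and~2, the group $N$ contains $[R(\kk),R(\kk)]$ for every half-space $\kk$. Let $\xi$ be a site occurring at $x$. By Proposition~\ref{prop:Half}, the group induced by $N_x$ on $\xi$ contains $\Alt(\xi\setminus\{\hat\hh\})$ for each $\hat\hh\in\xi$, so it is transitive. Now let $\lambda$ be a chamber and let $a,a'$ have the same type. Taking $x=\lambda a$, we see that $\lambda$ and $\lambda aa'$ lie in the same $N$-orbit. The result follows from Lemma~\ref{lem:X}(ii).
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:Main} and its corollaries}\label{sec:Proofs}

We use the normal subgroup theorem in the following form.

\begin{thm}[{Bader--Shalom \cite[Theorem~1.1]{BS}}]\label{thm:BS}
Let $H_1,H_2$ be non-discrete, non-compact, compactly generated, totally disconnected, second countable locally compact groups, in each of which every non-trivial closed normal subgroup is cocompact. Then any cocompact lattice in $H_1\times H_2$ with dense projections is just-infinite.
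\end{thm}

\begin{cor}\label{cor:JI}
Let $L_1,L_2$ be irreducible, and assume that $d_s\geq8$ for all types $s$. Let $\Gamma\leq\Aut^0(X_1)\times\Aut^0(X_2)$ be a discrete subgroup acting cocompactly on $X_1\times X_2$. Assume that, for $i=1$ and $2$, the image of $\Gamma$ in $\Aut^0(X_i)$ is transitive on chambers and satisfies (Loc1) and (Loc2). Then $\Gamma$ is just-infinite.
\end{cor}
\begin{proof}
Let $H_i$ be the closure of the image of $\Gamma$ in $\Aut^0(X_i)$. It acts properly and cocompactly on an infinite connected locally finite graph, so it is compactly generated and not compact. It is not discrete by Corollary~\ref{cor:Orbits}. Its non-trivial closed normal subgroups are cocompact by Proposition~\ref{prop:JNC}. Since $\Gamma$ is a cocompact lattice in $H_1\times H_2$ with dense projections, Theorem~\ref{thm:BS} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
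Let $d_s-1$ be the rank of the free group at the vertex $s$. Choose $\rho\geq7$ so large that Theorem~\ref{thm:Tiling} applies, and let $\Gamma$ be the lattice it provides. This group is just-infinite by Corollary~\ref{cor:JI}, and it has no non-trivial finite quotient. So it is simple.

The group $\Lambda_1$ acts cocompactly on the convex subcomplex $X_1\times\{1\}$, so it is undistorted in $\Gamma$, and similarly for $\Lambda_2$. The remaining assertions follow from Lemma~\ref{lem:X}(i) and from Proposition~\ref{prop:Lattice}, applied to our tiling and to the tiling by single cells.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Dim}]
Set $k=n-1$. Let $L_1$ be the graph on $\{1,\dots,2k\}$ in which $i$ and $j$ are adjacent when $0<|i-j|<k$. Then $\omega(L_1)=k$. In the complement, the vertex $1$ is joined to $k+1,\dots,2k$ and the vertex $2k$ is joined to $1,\dots,k$, so $L_1$ is irreducible. Let $L_2$ be a single vertex. Give all free groups the same rank $r\geq\rho$, and let $\Gamma$ be as in Theorem~\ref{thm:Main}.

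A group $G$ with a finite classifying space is a duality group of dimension $m$ if and only if $H^*(G,\ZZ G)$ is torsion-free and concentrated in degree $m$, and its cohomological dimension is then $m$, see \cite[VIII.10]{Brown}. The group $\Lambda_1$ is built by successively amalgamating direct products of $k$ free groups over direct products of $k-1$ free groups. These are duality groups of dimensions $k$ and $k-1$ respectively. By the Mayer--Vietoris sequence, $\Lambda_1$ is a duality group of dimension $k$. Hence $\Lambda_1\times\Lambda_2$ is a duality group of dimension $n$. For both $G=\Gamma$ and $G=\Lambda_1\times\Lambda_2$ we have $H^*(G,\ZZ G)\cong H_c^*(X_1\times X_2)$. So $\Gamma$ is a duality group of dimension $n$ as well.

Finally, counting the cells of the Salvetti complex of $\Lambda_1$ gives
$$\chi(\Gamma)=(1-r)\sum_{\kappa}(-r)^{|\kappa|},$$
where $\kappa$ ranges over the cliques of $L_1$. This is a polynomial of degree $n$ in $r$ whose leading coefficient has sign $(-1)^n$. Thus infinitely many isomorphism classes arise as $r$ varies.
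\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Embed}]
Let $K$ be the defining graph of the given right-angled Artin group, so that $\omega(K)=k$. Let $L_1$ be the disjoint union of $K$ and one vertex. It is irreducible and $\omega(L_1)=k$. Let $L_2$ be a single vertex, and apply Theorem~\ref{thm:Main}. Choose one basis element in the free group at each vertex of $K$. These elements generate a copy of the given group, which is a retract of $\Lambda_1$. It is therefore undistorted in $\Lambda_1$, and hence in $\Gamma$.
\end{proof}

\end{document}
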